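\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ve}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Shadowing of Hydrostatic Flows by Perfect Fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sufficiently smooth solution of the hydrostatic Euler equations, in two or three dimensions, is locally in time a limit of classical solutions of the Euler equations in a thin layer. Neither stability nor analyticity is assumed. The initial data of the Euler solutions are chosen in the course of the proof, and the error in $H^k$ is quadratic in the aspect ratio. The time interval is determined by the velocity gradient and the pressure Hessian of the limit, and it is arbitrarily long near any shear flow. The result follows from a shadowing theorem for approximate Euler solutions that is uniform in the aspect ratio.
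\end{abstract}

\tableofcontents

\section{Introduction}

Many models of continuum mechanics are obtained by dropping a small term from a more fundamental equation. One can ask two different things of such a model. The first is that it be \textit{predictive}: every exact solution that starts near a solution of the model should stay near it. The second is that it be \textit{faithful}: every solution of the model should stay near some exact solution, which is then said to shadow it. The two are quite different when fast instabilities are present. Suppose, for instance, that the error $y$ made by a model obeys
\[
\ve^2\ddot y=y+r,\qquad 0\le t\le T,
\]
where $r$ is the term that was dropped. If $y(0)=\dot y(0)=0$ and $r\equiv\delta$, then $y=\delta(\cosh(t/\ve)-1)$, which is huge even when $\delta$ is a high power of $\ve$. If we impose $y(0)=y(T)=0$ instead, the maximum principle gives
\[
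\sup|y|\le\sup|r|
\]
for every $r$ and every $\ve$. Such a model is faithful without being predictive.

Our subject is the hydrostatic approximation for an ideal fluid. Let $n=1$ or $2$, let $\T^n=\mathbb R^n/(L\mathbb Z)^n$, and consider the Euler equations in the layer $\T^n\times(0,\ve)$. Dividing the vertical coordinate and the vertical velocity by $\ve$, we obtain a system for $u=(v,w)$ on the fixed domain $\Omega=\T^n\times(0,1)$, with coordinates $(x,z)$:
\begin{equation}\label{euler}
\begin{aligned}
\partial_tv+u\cdot\nabla v+\nabla_xp&=0,\\
\ve^2(\partial_tw+u\cdot\nabla w)+\partial_zp&=0,\\
\dv_xv+\partial_zw&=0,\qquad w|_{z=0,1}=0.
\end{aligned}
\end{equation}
The case $\ve=0$ is the \textit{hydrostatic Euler system}, also known as the homogeneous inviscid primitive equations; see \cite[\S4.6]{Lions}. It has been known since the work of Grenier \cite{Grenier} that this model is not predictive. This leaves the question of whether it is faithful. Does every smooth hydrostatic flow describe actual motions of a thin layer of fluid?

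We show that, locally in time, the answer is yes. For a hydrostatic solution $(v^0,w^0,p^0)$ on $[0,T]$, set
\begin{equation}\label{kappa}
\kappa:=\|\nabla_xv^0\|_{L^\infty}+\big(\|\partial_zv^0\|_{L^\infty}\|\nabla_xw^0\|_{L^\infty}\big)^{1/2}+\|\nabla_x^2p^0\|_{L^\infty}^{1/2},
\end{equation}
the norms being taken over $[0,T]\times\Omega$.

\begin{theorem}\label{main}
For each integer $k\ge8$ there is $c_k>0$, depending only on $k$, with the following property. Let $u^0\in C^1([0,T];H^{k+92}(\Omega))$ solve \eqref{euler} with $\ve=0$, and assume that $\kappa T\le c_k$. Then for every sufficiently small $\ve>0$ there is a solution $u^\ve\in C([0,T];H^k(\Omega))$ of \eqref{euler} such that
\[
\sup_{0\le t\le T}\|u^\ve(t)-u^0(t)\|_{H^k}\le C\ve^2,
\]
with $C$ independent of $\ve$.
\end{theorem}

This is contained in Theorem \ref{hydro}, which we deduce from the shadowing Theorem \ref{shadow}.

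The hypothesis $\kappa T\le c_k$ restricts only the length of the interval: every smooth solution satisfies it on all short enough intervals. Moreover, $\kappa$ vanishes on every shear flow $(U(z),0)$, stable or not, so the interval is long for solutions close to a shear. In the original variables, $u^\ve$ has vorticity of size $1/\ve$ unless $\partial_zv^0\equiv0$. Thus in three dimensions even the existence of $u^\ve$ for a time independent of $\ve$ is part of the assertion.

We stress that the initial datum $u^\ve(0)$ is produced by the proof. We make no claim about the Euler solution with datum exactly $u^0(0)$. Nor do we claim that one family $u^\ve$ serves for the whole lifespan of $u^0$. No attempt has been made to optimize the number of derivatives.

\begin{remark}[On the two-point problem]
As in the example above, the proof imposes conditions at both ends of the time interval. They are imposed on the displacement of the particles, which solves the Jacobi equation of Arnold's geodesic picture \cite{Arnold}. That the two-point problem is controlled by the pressure Hessian alone goes back to Brenier's proof that smooth solutions minimize the action for short times \cite{Brenier89}. Alp\"oge, Buckmaster and Coiculescu \cite{ABC} recently used this coercivity to invert the forced Jacobi equation in a construction of singular Euler flows. What is needed here in addition is a tame estimate for all derivatives, up to the boundary, that does not deteriorate as $\ve\to0$ (Lemma \ref{key}).
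\end{remark}

\subsection{On the hydrostatic limit}

With viscosity, the hydrostatic limit is well understood \cite{AG,LT}. Without it, the known results in finite regularity rest on stability. In two dimensions the limit was justified by Grenier \cite{Grenier} and Brenier \cite{Brenier03} for convex velocity profiles, and by Masmoudi and Wong \cite{MW} under the local Rayleigh condition $\partial_z^2v^0\ne0$. Strain and Wong \cite{SW} obtained an axisymmetric analogue. These arguments use a transported scalar vorticity and do not apply to general three-dimensional flows.

Near suitable profiles with an inflection point, the hydrostatic system is ill-posed in Sobolev spaces \cite{Renardy,HKN,ILT}, and convergence of the data does not imply convergence of the solutions \cite{Grenier}. Bianchini, Coti Zelati and Ertzbischoff \cite{BCE}, who also allow stratification, show that the limit can fail when the data converge in a high Sobolev norm at any given algebraic rate. Hence the data in Theorem \ref{main} cannot be replaced by arbitrary nearby ones. Hydrostatic flows that violate the Rayleigh condition do exist: they are constructed in \cite{KTVZ} for analytic data, and in \cite{KMVW} for data that are analytic in some regions and satisfy the Rayleigh condition in the others.

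Closest in spirit to the present paper is Brenier's work \cite{Brenier08}, which relates the hydrostatic system to generalized solutions of the least action problem, in which particles may split and cross. To our knowledge, Theorem \ref{main} is the first derivation of the hydrostatic system from classical Euler solutions that assumes neither stability nor analyticity of the limit. In particular, we know of no earlier derivation for general three-dimensional solutions of finite regularity.

\section{Shadowing in Thin Domains}\label{sec2}

Throughout this section $0<\ve\le1$. We split vectors into horizontal and vertical parts, $Y=(Y_h,Y_v)$, and call a field \textit{solenoidal} if $\dv Y=0$ and $Y_v=0$ at $z=0,1$. The space of solenoidal fields in $H^s(\Omega)$ is denoted by $H^s_{\rm sol}$. We set $X^s=H^1(0,T;H^s_{\rm sol})$, $X^\infty=\bigcap_sX^s$, and
\[
|f|_s:=\|f\|_{L^2(0,T;H^s)},\qquad \|u\|_s:=\|u\|_{H^1(0,T;H^s)}.
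\]
All Sobolev indices are nonnegative integers. A constant written $C_s$ depends only on $s$. A constant written $C$ may depend on $T$, on $L$, on the Sobolev indices and on the bound $K$ in the statement at hand. No constant depends on $\ve$ unless we say so.

\subsection{Approximate solutions and their shadows}

Let
\[
E=\operatorname{diag}(1,\dots,1,\ve),\qquad\nabla_\ve=E^{-1}\nabla,\qquad D=\partial_t+u\cdot\nabla .
\]
Then \eqref{euler} says that $u$ is solenoidal and $EDu+\nabla_\ve p=0$. Denote by $\PP_\ve$ the orthogonal projection of $L^2(\Omega)$ onto $EH^0_{\rm sol}$. Its kernel consists of the fields $\nabla_\ve q$. For an arbitrary solenoidal $u$, we define the \textit{residual} $\F(u)$, the pressure $p$ and its Hessian $H(u)$ by
\begin{equation}\label{residual}
\F(u):=\PP_\ve EDu,\qquad EDu+\nabla_\ve p=\F(u),\qquad H(u):=\nabla_\ve^2p .
\end{equation}
Thus $u$ solves \eqref{euler} exactly when $\F(u)=0$.

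\medskip
\noindent\textbf{Assumption 1.} A velocity field $u$ and a matrix field $H$ satisfy Assumption 1 with constant $c$ if
\[
T\|\nabla u\|_{L^\infty((0,T)\times\Omega)}+T^{3/2}\|H\|_{L^2(0,T;L^\infty)}\le c .
\]

\begin{theorem}[Uniform Shadowing]\label{shadow}
Let $k\ge8$ and $m=k+91$. There is $c'_k>0$, depending only on $k$, such that for all $K,T,L>0$ there are $\delta_0,C>0$ with the following property. Let $0<\ve\le1$ and $0<\delta\le\delta_0$. Suppose that $\bar u\in X^m$ obeys
\[
\|\bar u\|_m\le K,\qquad|\F(\bar u)|_{m-1}\le\delta,
\]
and that $(\bar u,H(\bar u))$ satisfies {\rm\textbf{Assumption 1}} with constant $c_k'$. Then \eqref{euler} has a solution $u\in X^k$ with
\[
\|u-\bar u\|_k\le C\delta .
\]
\end{theorem}

\begin{remark}
The gradient in Assumption 1 is taken in the rescaled variables. The physical velocity gradient is $E(\nabla u)E^{-1}$, which contains $\ve^{-1}\partial_zv$. An energy estimate for the Cauchy problem sees this large entry and loses a factor $e^{CT/\ve}$. The estimates below never see it.
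\end{remark}

\subsection{Estimates independent of the aspect ratio}

We use freely the embedding $H^2\subset L^\infty$, the bound $\sup_t\|u\|_{H^s}\le C\|u\|_s$, and Moser's inequality \cite{Moser}
\begin{equation}\label{moser}
\|\partial^\alpha f\,\partial^\beta g\|_{L^2}\le C\big(\|f\|_{L^\infty}\|g\|_{H^r}+\|f\|_{H^r}\|g\|_{L^\infty}\big),\qquad|\alpha|+|\beta|\le r .
\end{equation}
We also need smoothing operators $J_\theta$, $\theta\ge1$, acting on solenoidal fields. To define them, apply Stein's extension to $\T^n\times\mathbb R$, cut off the frequencies above $\theta$, restrict to $\Omega$, and apply $\PP_1$. For $r\le s$,
\begin{equation}\label{smoothing}
\|J_\theta W\|_s\le C\theta^{s-r}\|W\|_r,\qquad\|W-J_\theta W\|_r\le C\theta^{r-s}\|W\|_s,
\end{equation}
and $J_\theta\to1$ strongly on $H^s_{\rm sol}$ as $\theta\to\infty$.

Vertical derivatives do not respect the boundary condition, so we replace them by components of the curl. Put
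\[
RZ:=\partial_zZ_h-\ve\nabla_xZ_v,\qquad
\mathcal A_s:=\{\partial_x^\alpha:|\alpha|=s\}\cup\{\partial_{x,z}^\beta R:|\beta|=s-1\},
\]
so that $\mathcal A_0$ consists of the identity. Note that $R\nabla_\ve q=0$.

\begin{lemma}\label{basic}
Let $Y$ be solenoidal and $Z=EY$.
\begin{enumerate}
\item[(i)] For $|\gamma|=s$, each component of $\partial^\gamma Z$ is a linear combination of the components of the $AZ$, $A\in\mathcal A_s$, with constant coefficients bounded by $C_s$.
\item[(ii)] $\|\PP_\ve f\|_{H^s}\le C\|f\|_{H^s}$ for every vector field $f$.
\item[(iii)] $\|Y\|_{H^s}\le C\|Y_h\|_{H^{s+1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction on the number of $z$-derivatives from
\[
\partial_zZ_h=RZ+\ve\nabla_xZ_v,\qquad\partial_zZ_v=-\ve\dv_xZ_h .
\]
In (ii) we may take $f$ smooth. Then $\PP_\ve f$ is smooth, by regularity for the Neumann problem. Since $\PP_\ve$ commutes with $\partial_x$ and $R\PP_\ve f=Rf$, we have $\|A\PP_\ve f\|_{L^2}\le\|Af\|_{L^2}$ for all $A\in\mathcal A_s$, and (i) applies. Part (iii) follows from $Y_v=-\int_0^z\dv_xY_h\,dz'$.
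\end{proof}

Although $H(u)$ contains $\ve^{-2}\partial_z^2p$, it is bounded uniformly in $\ve$.

\begin{lemma}\label{hessian}
If $u,u'$ are solenoidal and $\|u\|_5,\|u'\|_5\le K$, then
\[
|\F(u)|_s\le C\|u\|_{s+1},\qquad|H(u)|_s\le C\|u\|_{s+3},\qquad|H(u)-H(u')|_2\le C\|u-u'\|_5 .
\]
\end{lemma}

\begin{proof}
The acceleration $a=Du=\partial_tu+\dv(u\otimes u)$ obeys $|a|_s\le C\|u\|_{s+1}$ by \eqref{moser}. The first bound follows from Lemma \ref{basic}(ii). Let $b=(\nabla_xp,\ve^{-2}\partial_zp)$. By \eqref{residual},
\begin{equation}\label{Hformula}
b=E^{-1}\F(u)-a,\qquad
H(u)=\begin{pmatrix}\nabla_xb_h&\ve\nabla_xb_v\\ \ve(\nabla_xb_v)^{\mathsf T}&\partial_zb_v\end{pmatrix}.
\end{equation}
The field $E^{-1}\F(u)$ is solenoidal and has the same horizontal part as $\F(u)$. Lemma \ref{basic}(ii),(iii) therefore gives $|H(u)|_s\le C|b|_{s+1}\le C|a|_{s+2}$. Finally, $H(u)$ is linear in $a$, and $|a-a'|_4\le C\|u-u'\|_5$.
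\end{proof}

\subsection{The two-point problem}

Given $u$, $H$ and $f$, we look for a solenoidal field $Y$ such that $Z=EY$ solves
\begin{equation}\label{jacobi}
\PP_\ve\big(D^2Z+HZ-f\big)=0,\qquad Z|_{t=0}=Z|_{t=T}=0 .
\end{equation}
The size of a solution is measured by
\[
\mathcal E_s:=\sup_{0\le t\le T}\|Z\|_{H^s}+|DZ|_s .
\]

\begin{lemma}\label{key}
For each $S\ge3$ there is $c_*(S)\in(0,1]$, depending only on $S$, with the following property. Let $u\in X^\infty$, and let $H$ be a matrix field with $|H|_s<\infty$ for all $s$. Suppose that $(u,H)$ satisfies {\rm\textbf{Assumption 1}} with constant $c_*(S)$ and that $\|u\|_5+|H|_5\le K$. Then for each $f\in L^2(0,T;H^S)$, the problem \eqref{jacobi} has a solution such that
\begin{equation}\label{tame}
\mathcal E_s\le C\big(|f|_s+(\|u\|_s+|H|_s)|f|_3\big),\qquad3\le s\le S .
\end{equation}
The solution has the form $Y\circ\Phi=(\nabla\Phi)y$, where $\Phi$ is the flow of $u$ and $y$ belongs to
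\[
\mathcal X:=(H^2\cap H^1_0)(0,T;H^S_{\rm sol}).
\]
\end{lemma}

\begin{proof}
Write $c=c_*(S)\le1$ and $G=\nabla\Phi$. The maps $\Phi(t)$ are volume preserving diffeomorphisms of $\overline\Omega$, smooth in space and $H^2$ in time. Each $y\in\mathcal X$ thus defines a solenoidal field $Y$, vanishing at $t=0,T$, by $Y\circ\Phi=Gy$.

\medskip
\noindent\textit{Step 1: the a priori estimate.} Suppose that $y$ is smooth in space, and let $f=\PP_\ve(D^2Z+HZ)$, so that $D^2Z+HZ+\nabla_\ve q=f$ for some $q$. In this step, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2((0,T)\times\Omega)$. Since $u$ is solenoidal, $\langle Dg,h\rangle=-\langle g,Dh\rangle$ whenever $h$ vanishes at $t=0,T$.

Fix $0\le s\le S$ and $A\in\mathcal A_s$. The pressure term is orthogonal to $AZ$. Indeed, if $A=\partial_x^\alpha$ then $AZ\in EH^0_{\rm sol}$ and $A\nabla_\ve q=\nabla_\ve Aq$, while otherwise $A\nabla_\ve q=0$. We apply $A$ to the equation, write $AD^2=D^2A-D[D,A]-[D,A]D$, and pair with $AZ$. This gives
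\begin{equation}\label{identity}
\|DAZ\|^2=\langle[D,A]Z,DAZ\rangle-\langle[D,A]DZ,AZ\rangle+\langle A(HZ-f),AZ\rangle .
\end{equation}
With the convention $\mathcal E_{-1}=0$, define
\[
N_s^2:=\sum_{|\gamma|=s}\|D\partial^\gamma Z\|^2,\qquad
\mathcal R_s:=|f|_s+\mathcal E_{s-1}+\mathbf 1_{s>3}\,(\|u\|_s+|H|_s)\,\mathcal E_3 .
\]
The coefficients in Lemma \ref{basic}(i) are constant, so
\begin{equation}\label{equiv}
N_s^2\le C_s\sum_{A\in\mathcal A_s}\|DAZ\|^2 .
\end{equation}
Integration along the flow from $t=0$ gives
\begin{equation}\label{poincare}
\sup_t\|\nabla^sZ\|_{L^2(\Omega)}\le C_s\sqrt T\,N_s,\qquad\|\nabla^sZ\|\le C_sTN_s .
\end{equation}

Next let $|\gamma|=s$. At each time, the Leibniz rule yields
\begin{align*}
\|[D,\partial^\gamma]g\|_{L^2}&\le C_s\|\nabla u\|_{L^\infty}\|\nabla^sg\|_{L^2}+C\big(\|u\|_{H^5}\|g\|_{H^{s-1}}+\mathbf 1_{s>3}\|u\|_{H^s}\|g\|_{H^3}\big),\\
\|\partial^\gamma(Hg)\|_{L^2}&\le C_s\|H\|_{L^\infty}\|\nabla^sg\|_{L^2}+C\big(\|H\|_{H^5}\|g\|_{H^{s-1}}+\mathbf 1_{s>3}\|H\|_{H^s}\|g\|_{H^3}\big),
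\end{align*}
where the brackets are absent if $s=0$. In each line the first term collects the products with $s$ derivatives on $g$. If $s\le3$, the other products are estimated by putting the coefficient in $L^\infty$. If $s>3$, they are estimated by \eqref{moser}, applied to $(\nabla^2u,\nabla g)$ with $r=s-2$ and to $(\nabla H,g)$ with $r=s-1$. The same bounds hold with $A$ in place of $\partial^\gamma$, because $\ve\le1$.

Take $g=Z$ and use \eqref{poincare} and Assumption 1. We find
\[
\|[D,\partial^\gamma]Z\|+\|[D,A]Z\|\le C_scN_s+C\mathcal R_s,\qquad\|A(HZ-f)\|\le C_s\frac cTN_s+C\mathcal R_s .
\]
In particular $\|\nabla^sDZ\|\le C_sN_s+C\mathcal R_s$. Taking $g=DZ$ then gives
\[
\|[D,A]DZ\|\le C_s\frac cTN_s+C\mathcal R_s .
\]
Since $\|DAZ\|\le C_sN_s$ and $\|AZ\|\le C_sTN_s$, it follows from \eqref{identity} and \eqref{equiv} that
\[
N_s^2\le C_scN_s^2+CN_s\mathcal R_s .
\]
We choose $c$ so that $C_sc\le\frac12$ for all $s\le S$. Then $N_s\le C\mathcal R_s$, and hence $\mathcal E_s\le C\mathcal R_s$. Induction over $s=0,\dots,3$ gives $\mathcal E_3\le C|f|_3$, and induction over $s=4,\dots,S$ gives \eqref{tame}.

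We have $(D^jZ)\circ\Phi=E\,\partial_t^j(Gy)$ for $j\le2$. Both sides of \eqref{tame} are therefore continuous functions of $y\in\mathcal X$, and by density the estimate holds for all such $y$. By Lemma \ref{basic}(ii), it also holds for any $f$ for which \eqref{jacobi} is satisfied.

\medskip
\noindent\textit{Step 2: existence.} In this step only, constants may depend on $\ve$, $u$ and $H$. For $0\le\tau\le1$, the pair $(\tau u,\tau H)$ satisfies the hypotheses of the lemma. Let $\Phi$ now be the flow of $\tau u$, let $G=\nabla\Phi$, and define $\mathcal L_\tau:\mathcal X\to L^2(0,T;H^S_{\rm sol})$ by
\[
\mathcal L_\tau y:=\PP_1\big[G^{\mathsf T}E^2\partial_t^2(Gy)+\tau G^{\mathsf T}E(H\circ\Phi)EGy\big]=\PP_1\big[M_2\ddot y+M_1\dot y+M_0y\big].
\]
The matrices $M_j$ are smooth in space. In time, $M_2=G^{\mathsf T}E^2G$ and $M_1$ are continuous and $M_0$ is square integrable. They depend continuously on $\tau$ in these classes, so $\mathcal L_\tau$ is continuous in $\tau$ in operator norm. Because $G^{\mathsf T}(\nabla q)\circ\Phi=\nabla(q\circ\Phi)$, the problem \eqref{jacobi} for $(\tau u,\tau H)$ is equivalent to
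\[
\mathcal L_\tau y=\PP_1\big[G^{\mathsf T}E\,(f\circ\Phi)\big].
\]
Given $y\in\mathcal X$, this holds with $f\circ\Phi=E^{-1}G^{-\mathsf T}\mathcal L_\tau y$. Step 1 then shows that
\[
\sup_t\|y\|_{H^S}+|\dot y|_S\le C|\mathcal L_\tau y|_S .
\]

At each time, $\eta\mapsto\PP_1M_2\eta$ is an isomorphism of $H^S_{\rm sol}$, with inverse bounded uniformly in $t$ and $\tau$. The inverse is $g\mapsto M_2^{-1}(g+\nabla q)$, where $q$ solves the elliptic Neumann problem expressing that this field is solenoidal. Consequently $|\ddot y|_S\le C|\mathcal L_\tau y|_S$ as well, and
\[
\|y\|_{\mathcal X}\le C|\mathcal L_\tau y|_S\qquad\text{uniformly in }\tau .
\]
The operator $\mathcal L_0=\PP_1E^2\partial_t^2$ is invertible. By the method of continuity, so is $\mathcal L_1$.
\end{proof}

\subsection{Proof of the Uniform Shadowing Theorem}

The residual is a quadratic function of the velocity:
\begin{equation}\label{quadratic}
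\F(u+V)=\F(u)+\F'(u)V+\PP_\ve E(V\cdot\nabla V),\qquad\F'(u)V:=\PP_\ve E(DV+V\cdot\nabla u).
\end{equation}
We first turn Lemma \ref{key} into an approximate Newton step.

\begin{lemma}\label{newton}
Let $S\ge4$ and let $u\in X^\infty$ with $\|u\|_8\le K$. Suppose that $(u,H(u))$ satisfies {\rm\textbf{Assumption 1}} with constant $c_*(S)$. Then there are solenoidal fields $Y$ and $V$ such that
\begin{equation}\label{approxinv}
\F(u)+\F'(u)V=-\PP_\ve\big(Y\cdot\nabla\F(u)\big)
\end{equation}
and, for $4\le s\le S$,
\begin{equation}\label{Vbound}
\sup_t\|Y\|_{H^{s-1}}+\|V\|_{s-4}\le C\Lambda_s,\qquad\Lambda_s:=|\F(u)|_s+\|u\|_{s+3}\,|\F(u)|_4 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\F=\F(u)$. By Lemma \ref{hessian}, we may apply Lemma \ref{key} with $H=H(u)$ and $f=-\F$. This yields $Y$ and $Z=EY$ with $\mathcal E_s\le C\Lambda_s$. Define
\[
V:=DY-Y\cdot\nabla u .
\]
Then $V\circ\Phi=G\dot y$, so $V$ is solenoidal. With $a=Du$ we have $\ddot G=(\nabla a\circ\Phi)G$, and therefore
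\[
(DV+V\cdot\nabla u)\circ\Phi=G\ddot y+2\dot G\dot y=(D^2Y-Y\cdot\nabla a)\circ\Phi .
\]
Now $Ea=\F-\nabla_\ve p$ and $Y\cdot\nabla=Z\cdot\nabla_\ve$. Hence
\[
E(DV+V\cdot\nabla u)=D^2Z+H(u)Z-Y\cdot\nabla\F,
\]
and \eqref{approxinv} follows on applying $\PP_\ve$.

Lemma \ref{basic}(iii) gives $\sup_t\|Y\|_{H^{s-1}}\le C\Lambda_s$. As $\Lambda_4\le C|\F|_4$, we get in particular $\|Y\|_{L^\infty}\le C|\F|_4$. From $V_h=DZ_h-Y\cdot\nabla v$ and \eqref{moser} we obtain $|V_h|_{s-1}\le C\Lambda_s$. Using Lemma \ref{basic}(iii) again,
\[
|V|_{s-2}\le C\Lambda_s,\qquad|V|_2\le C|\F|_4 .
\]
Since $\partial_tV$ is solenoidal, \eqref{approxinv} can be rewritten as
\[
E\partial_tV=-\F-\PP_\ve\sum_j\partial_j\big(Y_j\F+u_jEV+V_jEu\big).
\]
By \eqref{moser} and Lemma \ref{basic}(ii),
\[
|\partial_tV_h|_{s-3}\le C\Big(|\F|_{s-2}+\sup_t\|Y\|_{H^{s-2}}+|V|_{s-2}+\|u\|_{s-2}|V|_2\Big)\le C\Lambda_s .
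\]
Here we used that $\|Y\|_{L^\infty}$, $\|u\|_{L^\infty}$ and $|\F|_2$ are bounded in terms of $K$. A last application of Lemma \ref{basic}(iii) gives $|\partial_tV|_{s-4}\le C\Lambda_s$.
\end{proof}

The loss of derivatives in \eqref{Vbound} is handled by a Nash--Moser iteration with an approximate inverse, as in \cite{Moser,Zehnder}. We give the iteration in full, since only finitely many Sobolev indices are available and the constants must not depend on $\ve$.

\begin{proof}[Proof of Theorem \ref{shadow}]
Set
\[
\ell=k-4,\qquad\sigma=k+84,\qquad S=\sigma+4=m-3,\qquad c_k'=\tfrac14c_*(S).
\]
The maps $\F:X^m\to L^2(0,T;H^{m-1})$ and $H:X^m\to L^2(0,T;H^2)$ are continuous. We may thus replace $\bar u$ by $J_\theta\bar u$, with $\theta$ so large that $\|J_\theta\bar u-\bar u\|_m\le\delta$, at the price of doubling $K$, $\delta$ and $c'_k$. So assume that $\bar u\in X^\infty$ and that Assumption 1 holds with constant $\frac12c_*(S)$. By Lemma \ref{hessian}, there is $\rho\in(0,1]$, independent of $\ve$ and $\delta$, such that Lemma \ref{newton} applies with uniform constants to every
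\begin{equation}\label{ball}
u\in X^\infty\quad\text{with}\quad\|u-\bar u\|_k\le\rho .
\end{equation}

\noindent\textit{One step.} For such a $u$ and for $\theta\ge1$, let $u^+=u+J_\theta V\in X^\infty$. By \eqref{quadratic} and \eqref{approxinv},
\begin{equation}\label{newres}
\F(u^+)=-\PP_\ve\big(Y\cdot\nabla\F(u)\big)-\F'(u)(V-J_\theta V)+\PP_\ve E(J_\theta V\cdot\nabla J_\theta V).
\end{equation}
Put $e=|\F(u)|_\ell$ and $B=1+\|u\|_\sigma$, and define $e^+,B^+$ in the same way from $u^+$. Taking $s=\ell$, $\sigma-3$ and $\ell+1$ in \eqref{Vbound}, we have
\[
\|V\|_{k-8}\le Ce,\qquad\|V\|_{\sigma-7}\le CB,\qquad\sup_t\|Y\|_{H^\ell}\le C|\F(u)|_{\ell+1}.
\]
In the norm $|\cdot|_\ell$, the three terms on the right of \eqref{newres} are bounded by constant multiples of
\begin{equation}\label{three}
|\F(u)|_{\ell+1}^2,\qquad\|V-J_\theta V\|_k,\qquad\|J_\theta V\|_k^2 .
\end{equation}
Interpolation between $|\F(u)|_\ell=e$ and $|\F(u)|_{\ell+20}\le CB$ bounds the first of these by $Ce^{19/10}B^{1/10}$. Using \eqref{smoothing} for the others, we arrive at
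\begin{equation}\label{step}
\|u^+-u\|_k\le C\theta^8e,\qquad B^+\le C\theta^7B,\qquad e^+\le C\big(e^{19/10}B^{1/10}+\theta^{-77}B+\theta^{16}e^2\big).
\end{equation}

\noindent\textit{The first step.} For $u=\bar u$, the hypotheses give $\Lambda_S\le C\delta$, and so $\|V\|_\sigma\le C\delta$. Let $u_0=\bar u+J_{1/\delta}V$. Each quantity in \eqref{three} is then at most $C\delta^2$. Hence
\[
\|u_0-\bar u\|_k\le C\delta,\qquad B_0\le C,\qquad e_0\le C\delta^2,
\]
where $e_j$ and $B_j$ denote the values of $e$ and $B$ for $u_j$.

\medskip
\noindent\textit{The iteration.} Let $\theta_0=\delta^{-3/80}$ and $\theta_{j+1}=\theta_j^{3/2}$, and let $u_{j+1}=u_j^+$ with $\theta=\theta_j$. We claim that, if $\delta_0$ is small enough, every $u_j$ satisfies \eqref{ball} and
\begin{equation}\label{induction}
e_j\le\theta_j^{-40},\qquad B_j\le\theta_j^{16}.
\end{equation}
This holds for $j=0$, because $\theta_0^{-40}=\delta^{3/2}$. If it holds up to the index $j$, then \eqref{step} gives
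\[
e_{j+1}\le C\big(\theta_j^{-74}+\theta_j^{-61}+\theta_j^{-64}\big)\le\theta_j^{-60}=\theta_{j+1}^{-40},\qquad
B_{j+1}\le C\theta_j^{23}\le\theta_j^{24}=\theta_{j+1}^{16},
\]
as well as
\[
\|u_{j+1}-\bar u\|_k\le C\delta+C\sum_{i\le j}\theta_i^{-32}\le C\delta+C\delta^{6/5}\le\rho .
\]
This proves the claim. Since $\|u_{j+1}-u_j\|_k\le C\theta_j^{-32}$, the sequence converges in $X^k$ to some $u$ with $\|u-\bar u\|_k\le C\delta$. By \eqref{induction}, $\F(u)=0$.
\end{proof}

\section{Applications to Hydrostatic Flows}

\subsection{The hydrostatic limit}

We now prove a version of Theorem \ref{main} in which $u^0$ need only solve the hydrostatic system approximately. The value $\ve=0$ is allowed, so the statement includes a shadowing theorem for the hydrostatic system itself.

\begin{theorem}[Shadowing of Hydrostatic Flows]\label{hydro}
For each $k\ge8$ there is $c_k>0$, depending only on $k$, such that for all $K,T,L>0$ there are $\delta_1,C>0$ with the following property. Let $u^0=(v^0,w^0)\in X^{k+92}$ and $p^0=p^0(t,x)$ satisfy
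\[
\partial_tv^0+u^0\cdot\nabla v^0+\nabla_xp^0=r,\qquad\|u^0\|_{k+92}\le K,\qquad\kappa T\le c_k,
\]
with $\kappa$ as in \eqref{kappa}. If $\ve\ge0$ and $\delta:=|r|_{k+90}+\ve^2<\delta_1$, then \eqref{euler} has a solution $u^\ve\in X^k$ with
\[
\|u^\ve-u^0\|_k\le C\delta .
\]
\end{theorem}

Theorem \ref{main} is the case $r=0$.

\begin{proof}
\textit{Step 1: rescaling.} For $\lambda>0$, the substitution
\[
x=\lambda x',\qquad v=\lambda v',\qquad w=w',\qquad p=\lambda^2p',\qquad\ve=\lambda\ve'
\]
preserves \eqref{euler} and replaces $L$ by $L/\lambda$. It leaves $\nabla_xv^0$ and $\nabla_x^2p^0$ unchanged, divides $\partial_zv^0$ by $\lambda$, and multiplies $\nabla_xw^0$ by $\lambda$. Since $\kappa T\le c_k$, there are $\lambda>0$ with
\[
\lambda^{-1}T\|\partial_zv^0\|_{L^\infty}\le c_k,\qquad\lambda T\|\nabla_xw^0\|_{L^\infty}\le c_k .
\]
Take the one closest to $1$. Then $\lambda$ and $\lambda^{-1}$ are bounded in terms of $k,K,T,L$. The constant $c_k'$ of Theorem \ref{shadow} does not depend on $L$, so we may work in the new variables. As $\partial_zw^0=-\dv_xv^0$, we can thus assume that
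\begin{equation}\label{small}
T\|\nabla u^0\|_{L^\infty}\le C_0c_k,\qquad T^2\|\nabla_x^2p^0\|_{L^\infty}\le c_k^2 .
\end{equation}
Here and below $C_0$ is an absolute constant. We take $\delta_1$ so small that the new aspect ratio is at most $1$.

\medskip
\noindent\textit{Step 2: the case $\ve>0$.} Let $a=\partial_tu^0+u^0\cdot\nabla u^0$ and $I=\int_0^za_v\,dz'$. Since $a_h=r-\nabla_xp^0$ and $\partial_zp^0=0$,
\[
Ea=-\nabla_\ve(p^0-\ve^2I)+(r-\ve^2\nabla_xI,\,0).
\]
We have $|a|_{k+91}\le C$, so Lemma \ref{basic}(ii) gives
\[
|\F(u^0)|_{k+90}\le C\delta .
\]

It remains to check Assumption 1. By Lemma \ref{basic}(iii), the field $b$ in \eqref{Hformula} satisfies $|b+a|_3\le C\delta$. Since $u^0$ is divergence free,
\[
\partial_za_v=\dv a-\dv_xa_h=\sum_{i,j}\partial_iu^0_j\,\partial_ju^0_i+\Delta_xp^0-\dv_xr .
\]
Thus \eqref{Hformula} shows that, up to an error of size $C(\delta+\ve)$ in the norm $|\cdot|_2$,
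\[
H(u^0)=\begin{pmatrix}\nabla_x^2p^0&0\\0&-\Delta_xp^0-\sum_{i,j}\partial_iu^0_j\,\partial_ju^0_i\end{pmatrix}.
\]
Together with \eqref{small}, this yields
\[
T\|\nabla u^0\|_{L^\infty}+T^{3/2}\|H(u^0)\|_{L^2(0,T;L^\infty)}\le C_0(c_k+c_k^2)+C\sqrt\delta .
\]
Fix $c_k$ so that $C_0(c_k+c_k^2)\le c_k'/2$, and then take $\delta_1$ small. Theorem \ref{shadow}, applied with $\bar u=u^0$, gives the conclusion.

\medskip
\noindent\textit{Step 3: the case $\ve=0$.} The solutions from Step 2 are bounded in $X^k$ as $\ve\to0$. A subsequence converges weakly in $X^k$, and strongly in $C([0,T];H^{k-1})$, to some $u=(v,w)$ with $\|u-u^0\|_k\le C|r|_{k+90}$. For each $\ve>0$ we have $\PP_1E^2(\partial_tu^\ve+u^\ve\cdot\nabla u^\ve)=0$. Passing to the limit, $\PP_1(\partial_tv+u\cdot\nabla v,0)=0$. This is \eqref{euler} with $\ve=0$.
\end{proof}

\subsection{Flows near an arbitrary shear}

Let $u_*=(U(z),0)$ be a smooth shear flow, with $U$ taking values in $\mathbb R^n$. The linearized hydrostatic system about $u_*$ is
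\begin{equation}\label{linear}
\partial_tV_h+U\cdot\nabla_xV_h+V_vU'+\nabla_xq=0,\qquad\partial_zq=0,\qquad V\text{ solenoidal}.
\end{equation}
Its growth rates can be unbounded \cite{Renardy}. Even so, each of its smooth solutions is the leading term of a nonlinear flow, on an interval of any length.

\begin{corollary}
Let $k\ge8$ and $T>0$, and let $(V,q)$ be a smooth solution of \eqref{linear} on $[0,T]$. For all sufficiently small $\eta>0$ and $\ve\ge0$, the system \eqref{euler} has a solution $u$ on $[0,T]$ with
\[
\sup_{0\le t\le T}\|u-u_*-\eta V\|_{H^k}\le C(\eta^2+\ve^2).
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{hydro} with $u^0=u_*+\eta V$ and $p^0=\eta q$. Then $r=\eta^2V\cdot\nabla V_h$ and $\kappa=O(\sqrt\eta)$.
\end{proof}

The smallness of $\kappa T$ was needed only to absorb the top order terms in Lemma \ref{key}. On longer intervals the two-point problem may have conjugate points, and our argument gives no information. We therefore close with the following

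\medskip
\noindent\textbf{Question.} Is every smooth hydrostatic flow shadowed by Euler flows on every compact subinterval of its lifespan?

\end{document}
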